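\documentclass[oneside]{amsart}
\usepackage[a4paper, total={6in, 8.5in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cp}{\mathbb{CP}^2}
\newcommand{\cpbar}{\overline{\mathbb{CP}}{}^2}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\Char}{\operatorname{Char}}
\newcommand{\Tor}{\operatorname{Tor}}
\newcommand{\scal}{\operatorname{scal}}

\title[Definite lattices bounded by integer surgeries]{On definite lattices bounded by integer surgeries along knots of arbitrary slice genus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
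We settle the cases left open in Golla and Scaduto's classification of the positive definite lattices bounded by positive integer surgeries on knots of slice genus at most two. For slice genus at most $g$ and surgery coefficient at least $2g-1$, we classify these lattices up to diagonal summands, with no hypothesis on torsion. We also prove that every rational homology sphere bounds only finitely many definite lattices up to diagonal summands, by answering a question of Elkies on long shadows. The tools are $\mathrm{PU}(2)$ monopoles, correction terms and theta series.
\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

All manifolds in this article are smooth, compact, connected and oriented, and all lattices are integral. A positive definite lattice splits uniquely as $L'\oplus\langle1\rangle^j$, where $L'$ is \emph{reduced}, meaning that it has no vector of square $1$. Two lattices are \emph{stably isomorphic} if their reduced parts are isomorphic.

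\begin{defn}
A lattice \emph{weakly fills} a rational homology $3$-sphere $Y$ if it is the intersection form on $H_2(W;\Z)/\Tor$ of a $4$-manifold $W$ with $\partial W=Y$. It \emph{fills} $Y$ if $W$ can be chosen with torsion-free homology.
\end{defn}

Which positive definite lattices fill the $n$-surgery $S^3_n(K)$ on a knot of slice genus $g_4(K)$? Building on work of Fr\o yshov \cite{Fro1} and Scaduto \cite{Sca}, Golla and Scaduto \cite{GS} answered this for $g_4(K)\leqslant 2$, except that they could not decide whether $\Gamma_{12}\oplus\langle n\rangle\oplus\langle1\rangle^j$ occurs for $n=2,3$. We show that it does not.

Let $\mathrm I_{1,k}$ be the lattice with orthogonal basis $h,e_1,\dots,e_k$, where $h^2=1$ and $e_i^2=-1$. The trefoil and cinquefoil lattices of \cite{GS} are
\[
\mathscr T_n=-(3h-e_1-\dots-e_{9-n})^\perp,\qquad \mathscr C_n=-(4h-2e_1-e_2-\dots-e_{13-n})^\perp,
\]
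with complements taken in $\mathrm I_{1,9-n}$ and $\mathrm I_{1,13-n}$. Thus $\mathscr T_1=E_8$ and $\mathscr C_1=\Gamma_{12}$.

\begin{theorem}\label{thm:genus2}
\emph{(i)} Let $g_4(K)\leqslant2$ and $n\geqslant1$. A nonzero positive definite lattice that fills $S^3_n(K)$ has the form $L\oplus\langle1\rangle^j$, where $j\geqslant0$ and $L$ is one of
\[
\langle n\rangle,\qquad \mathscr T_n\ (n\leqslant7),\qquad \mathscr C_n\ (n\leqslant11),\qquad E_8\oplus\langle2\rangle\oplus\langle1\rangle\ (n=2),\qquad E_8\oplus\langle3\rangle\ (n=3).
\]
\emph{(ii)} The list is optimal: by \cite{GS}, every entry occurs for the torus knot $T_{2,5}$.
\end{theorem}

The method works in every genus. Call $v=dh-\sum b_ie_i\in\mathrm I_{1,k}$, with $k\geqslant3$, \emph{normal} if
\[
b_1\geqslant\dots\geqslant b_k\geqslant0,\qquad d\geqslant b_1+b_2+b_3,
\]
and put $g(v)=\frac12(d-1)(d-2)-\sum\frac12b_i(b_i-1)$.

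\begin{theorem}\label{thm:large}
Let $g\geqslant0$ and $n\geqslant\max\{1,2g-1\}$.

\emph{(i)} If $g_4(K)\leqslant g$, every positive definite lattice that weakly fills $S^3_n(K)$ is stably isomorphic to $-v^\perp$ for a normal class $v$ with $v^2=n$ and $g(v)\leqslant g$.

\emph{(ii)} For every such $v$, there are a knot $K$ with $g_4(K)\leqslant g$ and an integer $j\geqslant0$ such that $-v^\perp\oplus\langle1\rangle^j$ weakly fills $S^3_n(K)$.
\end{theorem}

The closest earlier result for general $g$ is due to Naseri Sadr \cite{NS}, who classified the fillings for $n>4g+3$. In that range only $\langle n\rangle\oplus\langle1\rangle^j$ appears.

\begin{corollary}\label{cor:large}
\emph{(i)} In Theorem \ref{thm:large} (i), the reduced part has rank at most $\max\{1,4g+5-n\}$.

\emph{(ii)} If $g_4(K)\leqslant1$ and $n\geqslant 1$, a positive definite lattice that weakly fills $S^3_n(K)$ is stably isomorphic to $\langle n\rangle$, to $\mathscr T_n$ $(n\leqslant7)$, to $0$ $(n=4,9)$, or to $\langle2\rangle$ $(n=8)$. All of these occur for $T_{2,3}$.
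\end{corollary}

Part (ii) removes the torsion hypothesis from the genus one theorem of \cite{GS}. For $n=1$ it says that the Poincar\'e sphere bounds exactly two stable classes of definite lattices, which answers a question of Choe and Park \cite{CP}. This was proved for simply connected fillings in \cite{Fro1}, and for fillings without $2$-torsion in \cite{Sca}.

For the remaining coefficients we prove finiteness. A covector $\xi\in L^*$ is \emph{characteristic} if $\xi\cdot x\equiv x^2\pmod 2$ for all $x\in L$. For positive definite $L$ set
\[
\delta(L)=\rk L-\min\{\xi^2:\xi\in\Char(L)\}.
\]
Let $\rho(t)$ be the supremum of the ranks of reduced unimodular lattices with $\delta\leqslant8t$. Elkies \cite{Elk1,Elk2} showed that $\rho(0)=0$ and $\rho(1)=23$, and asked whether $\rho(t)$ is always finite. Gaulter \cite{Gau1,Gau2} proved this for $t=2,3$; see also \cite{NV}. Direct sums give $\rho(t)\geqslant23t$.

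\begin{theorem}\label{thm:shadow}
\emph{(i)} For every integer $t\geqslant 0$ we have $\rho(t)\leqslant625\,t^3$. \emph{(ii)} In fact $\rho(t)\leqslant25\,t$.
\end{theorem}

We separate the two bounds because (i) is elementary, whereas (ii) uses a recent preprint of Meng and Popa \cite{MP}. Nothing else here depends on that preprint.

\begin{theorem}\label{thm:finite}
\emph{(i)} Up to stable isomorphism, only finitely many positive definite lattices weakly fill a given rational homology $3$-sphere.

\emph{(ii)} For any knot $K$ and any $n\geqslant1$, the reduced part of a positive definite lattice that weakly fills $S^3_n(K)$ has rank at most $\rho(\lceil g_4(K)/2\rceil)+1$.
\end{theorem}

Part (i) was conjectured by Choe and Park \cite{CP}, who proved it when the $3$-manifold is spherical or also bounds a negative definite $4$-manifold. By Theorem \ref{thm:shadow} (ii), the bound in part (ii) is linear in the genus. This order of growth is optimal, since $\Gamma_{4g+4}$ fills $S^3_1(T_{2,2g+1})$; see \cite[Section 2]{Fro2}.

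The obstruction behind Theorems \ref{thm:genus2} and \ref{thm:large} is a linear relation among Seiberg--Witten invariants, which Feehan and Leness \cite{FL1,FL2} derived from the $\mathrm{PU}(2)$ monopole cobordism of Pidstrigach and Tyurin. It was applied to manifolds with $b^+>1$ in \cite{FKLM}, under a conjectural hypothesis on bubbling. We cap off a filling to obtain a manifold with $b^+=1$, and choose a metric for which the moduli spaces that would require this hypothesis are empty. A lattice argument, modelled on the classical adjunction process for rational surfaces, then gives the classification.

\subsubsection*{Outline.} Section \ref{sec:lattices} contains the lattice theory, including Theorem \ref{thm:shadow}. Section \ref{sec:obstructions} proves Theorem \ref{thm:finite} and parts (i) of Theorems \ref{thm:genus2} and \ref{thm:large}. Section \ref{sec:constructions} proves Theorem \ref{thm:large} (ii) and Corollary \ref{cor:large}.

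\section{Characteristic vectors}\label{sec:lattices}

\subsection{Long shadows}

Let $L$ be positive definite and unimodular of rank $r$, with $\delta(L)=8t$. Fix a characteristic vector $\xi_0$ of minimal square $N=r-8t$. Every characteristic vector has the form $\xi=\xi_0-2u$, and we put $\epsilon(\xi)=(-1)^{u^2}=(-1)^{\xi_0\cdot u}$. Since $\xi^2=N+4(u^2-\xi_0\cdot u)$, we have $u^2\geqslant\xi_0\cdot u$ for all $u\in L$. The shortest characteristic vectors correspond to
\[
\mathcal A=\{u\in L:u^2=\xi_0\cdot u\},\qquad\text{and we set}\qquad A(y)=\sum_{u\in\mathcal A}y^{u^2}.
\]

\begin{lemma}\label{lemma:theta}
If $p$ is a polynomial on $L\otimes\R$ of degree less than $r-12t$, then
\[
\vartheta_p(\tau)=\sum_{\xi\in\Char(L)}\epsilon(\xi)\,p(\xi)\,e^{\pi i\tau\xi^2/4}
\]
vanishes identically on the upper half-plane.
\end{lemma}

\begin{proof}
First let $p$ be harmonic and homogeneous of degree $l$. The Fourier transform of $p(x)e^{\pi i\tau x^2}$ is $(\tau/i)^{-r/2-l}p(x)e^{-\pi ix^2/\tau}$, up to a constant of modulus one. Poisson summation exchanges the translation by $\xi_0/2$ with the character $(-1)^{\xi_0\cdot u}$, and so
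\[
|\vartheta_p(-1/\tau)|=|\tau|^{r/2+l}|\vartheta_p(\tau)|.
\]
Also $|\vartheta_p(\tau+1)|=|\vartheta_p(\tau)|$, because $\xi^2\equiv r\pmod8$. If $\eta$ is Dedekind's function, the holomorphic function $\vartheta_p/\eta^{r+2l}$ therefore has $\mathrm{SL}_2(\Z)$-invariant modulus. Its order in $e^{2\pi i\tau}$ is at least
\[
\frac N8-\frac{r+2l}{24}=\frac{r-12t-l}{12}>0,
\]
so it vanishes by the maximum principle. A general $p$ is a sum of terms $(\xi^2)^jp_j(\xi)$ with $p_j$ harmonic and $\deg p_j\leqslant\deg p$. Multiplying by $\xi^2$ amounts to differentiating in $\tau$, so the lemma follows.
\end{proof}

The next lemma uses the polynomial method, in the manner of the Ray-Chaudhuri--Wilson theorem \cite{RW}. A related bound for short vectors in integral lattices appears in \cite{RSD}.

\begin{lemma}\label{lemma:count}
For $0\leqslant y<1$ we have $A(y)\leqslant(1-y)^{-r}$.
\end{lemma}

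\begin{proof}
For $u,u'\in\mathcal A$, the inequality $(u+u')^2\geqslant\xi_0\cdot(u+u')$ gives $u\cdot u'\geqslant0$. Consider the polynomial $f_u(x)=\binom{u\cdot x}{u^2}$, which has degree $u^2$ and satisfies $f_u(u)=1$. If $u'\neq u$ and $u'^2\leqslant u^2$, then $0\leqslant u\cdot u'<u^2$, so $f_u(u')=0$. Hence the $f_u$ are linearly independent, and at most $\binom{r+j}{j}$ elements of $\mathcal A$ have square at most $j$. Multiply this bound by $(1-y)y^j$ and sum over $j\geqslant 0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:shadow}]
Let $L$ be reduced and nonzero, so that $t\geqslant1$ by \cite{Elk1}.

(i) Suppose $r=\beta^2t^3$ with $\beta\geqslant25$. On $\mathcal A$ we have $\xi\cdot\xi_0=N-2u^2$. Taking the leading coefficient in Lemma \ref{lemma:theta}, with $p$ a polynomial in $\xi\cdot\xi_0$, shows that $(1+y)^{N-4t}$ divides $A(y)$. The involution $u\mapsto\xi_0-u$ gives $A(y)=y^NA(1/y)$, so $A$ is a linear combination of the polynomials $y^i(1+y)^{N-2i}$. Therefore
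\[
A(y)=(1+y)^NQ(z),\qquad z=\frac{y}{(1+y)^2},\qquad\deg Q\leqslant2t.
\]
Since $L$ is reduced, $A(y)=1+O(y^2)$, and so $Q'(0)=-N$. Lemma \ref{lemma:count} gives
\[
0\leqslant Q(z)\leqslant(1+y)^{8t}(1-y^2)^{-r}\qquad(0\leqslant y<1).
\]

We conclude with Markov's inequality, as Nisan and Szegedy \cite{NSz} do for Boolean functions. Let $y_0=\sqrt{t/r}=1/(\beta t)$ and $z_0=z(y_0)$. For $0\leqslant y\leqslant y_0$,
\[
0\leqslant 1-z^2/z_0^2\leqslant1-y^2/y_0^2\leqslant(1-y^2)^{r/t}.
\]
Thus $P(z)=Q(z)(1-z^2/z_0^2)^t$ has degree at most $4t$ and satisfies $0\leqslant P\leqslant(1+y_0)^{8t}$ on $[0,z_0]$. Markov's inequality yields
\[
(\beta^2-8)t^3\leqslant N=|P'(0)|\leqslant\frac{(4t)^2(1+y_0)^{8t}}{z_0}\leqslant16\,\beta t^3e^{10/\beta}<24\,\beta t^3,
\]
which is false for $\beta\geqslant25$.

(ii) Rank and $\delta$ are additive, so we may take $L$ indecomposable. Choose $\tau$ so that $E=\C/(\Z+\tau\Z)$ has no complex multiplication. The form on $L$ makes $E\otimes L$ a principally polarized abelian variety of dimension $r$, with endomorphism ring $\operatorname{End}(L)$. A polarized splitting would come from an orthogonal splitting of $L$, so the theta divisor is irreducible. A translate of it is cut out by
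\[
w\longmapsto\sum_{\xi\in\Char(L)}\epsilon(\xi)\,e^{\pi i\tau\xi^2/4+\pi i\,\xi\cdot w},
\]
which vanishes to order at least $r-12t$ at $w=0$, by Lemma \ref{lemma:theta}. Meng and Popa \cite[Theorem D]{MP} prove that an irreducible theta divisor on a principally polarized abelian variety of dimension $r$ has multiplicity at most $(r+1)/2$ at every point. Hence $r\leqslant24t+1\leqslant25t$.
\end{proof}

\begin{corollary}\label{cor:finite}
There are finitely many reduced lattices with bounded determinant and bounded $\delta$.
\end{corollary}

\begin{proof}
We may fix the discriminant bilinear form of $L$. Fix a positive definite lattice $M$ with the opposite discriminant form; one exists by \cite[Corollary 1.10.2]{Nik}, applied to a quadratic refinement. Gluing gives a unimodular overlattice $U$ of $L\oplus M$ in which $L=M^\perp$. Characteristic vectors of $U$ project to characteristic covectors of $L$, so $\delta(U)\leqslant\delta(L)+\rk M$.

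Write $U=U'\oplus\langle1\rangle^j$ with $U'$ reduced. Theorem \ref{thm:shadow} (i) bounds $\rk U'$. Since $L$ is reduced, each of the $j$ unit basis vectors pairs nontrivially with some member of a fixed basis $m_1,m_2,\dots$ of $M$. Hence $j\leqslant\sum m_i^2$. So $\rk L$ is bounded, and there are finitely many definite lattices of given rank and determinant.
\end{proof}

\subsection{Walls}

Let $H$ be a unimodular lattice of signature $(1,k)$, and put $\sigma=1-k$. For characteristic $c\in H$ set $\nu(c)=(c^2-\sigma)/8\in\Z$. We call $c$ a \emph{wall} if $\nu(c)\geqslant1$. For $D\in H$,
\begin{equation}\label{eq:nu}
\nu(c+2D)=\nu(c)+\tfrac12(D^2+c\cdot D),\qquad \nu(c+2D)+\nu(c-2D)=2\nu(c)+D^2.
\end{equation}
Walls are locally finite: as $v$ ranges over a compact set of real vectors of positive square, only finitely many walls have $|c\cdot v|$ below a given bound.

\begin{lemma}\label{lemma:sphere}
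Let $D\neq0$ and $D^2\geqslant0$. If no wall satisfies $|c\cdot D|\leqslant D^2$, then $D^\perp$ contains $k-1$ pairwise orthogonal vectors of square $-1$.
\end{lemma}

\begin{proof}
The hypothesis survives dividing $D$ by an integer, so let $D$ be primitive. Put $m=D^2$.

If $m=0$, choose $y$ with $y\cdot D=1$, and split $H=\langle D,y\rangle\oplus(-M)$. For $\xi\in\Char(M)$ the vector $(y^2)D+\xi$ is characteristic and orthogonal to $D$, so it is not a wall. Thus $\delta(M)\leqslant0$, and $M$ is diagonal by \cite{Elk1}.

If $m>0$, then $L=-D^\perp$ has rank $k$ and determinant $m$. Projection $H\to L^*$ is onto, so every $\xi\in\Char(L)$ is the projection of a characteristic $c$ with $|c\cdot D|\leqslant m$. Since $c$ is not a wall, $\xi^2\geqslant k-1+(c\cdot D)^2/m$. This is at least $k-1$, and at least $k-1+1/m$ if $m$ is odd. By Owens and Strle \cite[Theorem 1]{OSt}, these bounds force $L\cong\langle1\rangle^{k-1}\oplus\langle m\rangle$.
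\end{proof}

Now fix $v\in H$ with $v^2>0$ that is orthogonal to no wall. Call $x\cdot v$ the \emph{degree} of $x\in H$, and call a wall positive or negative according to the sign of its degree. Suppose there is a unique positive wall $c_0$ of least degree, and set
\[
\mathcal E=\{D\in H: c_0+2D\text{ is a positive wall}\}.
\]
Nonzero elements of $\mathcal E$ have positive degree. The model is a rational surface, with $c_0$ the anticanonical class and $\mathcal E$ the set of classes that are effective by Riemann--Roch. There $\nu(c_0-2D)$ is the arithmetic genus of $D$, and condition $(*)$ below says that a class of negative genus is numerically disconnected.

\begin{prop}\label{prop:chamber}
Suppose that $k\geqslant9$, that $\nu(c_0)=1$, and that the following holds.
\begin{itemize}
\item[$(*)$] If $D\in\mathcal E$ and $\nu(c_0-2D)<0$, there is a nonzero $A\in\mathcal E$ with $A\cdot v<D\cdot v$ and $A\cdot(D-A)\leqslant0$.
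\end{itemize}
Then there is an isometry $H\cong\mathrm I_{1,k}$ such that $h\cdot v>0$ and the positive walls are exactly those with $c\cdot h>0$.
\end{prop}

\begin{proof}
Call $D\in H$ \emph{tame} if any two walls differing by $2D$ have the same sign. Let $\mathcal X$ be the set of tame classes $E$ with $E^2=-1$ and $c_0\cdot E=1$. Then $\mathcal X\subset\mathcal E$.

\textbf{Step 1: properties of $\mathcal X$.} Let $E\in\mathcal X$. If $c$ is a wall, so is $c+2jE$ for every integer $j$ between $0$ and $c\cdot E$. Hence the reflection $c\mapsto c+2(c\cdot E)E$ preserves the signs of walls. Next, \eqref{eq:nu} gives
\begin{equation}\label{eq:subtract}
\nu(c_0+2A-2E)=\nu(c_0+2A)-1-A\cdot E.
\end{equation}
So if $A\in\mathcal E$ and $A\cdot E<0$, then $A-E\in\mathcal E$. In particular distinct $E,E'\in\mathcal X$ satisfy $E\cdot E'\geqslant0$, since $E-E'$ and $E'-E$ cannot both have positive degree.

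For a set $S\subset\mathcal X$ of pairwise orthogonal classes, let $E_S$ be their sum. Note that $\nu(c_0+2E_S)=1$.

\textbf{Step 2: a minimal nef class.} Call $D$ \emph{nef} if $D\cdot E\geqslant0$ for all $E\in\mathcal X$. Large multiples of $v$ are nef and lie in $\mathcal E$. Let $D$ be a nonzero nef element of $\mathcal E$ of least degree.

We claim that every $A\in\mathcal E$ of smaller degree has the form $E_S$. We induct on the degree. If $A\neq0$, then $A\cdot E<0$ for some $E\in\mathcal X$, and by induction $A-E=E_S$. Now \eqref{eq:subtract} forces $A\cdot E=-1$, that is, $E_S\cdot E=0$. Hence $E\notin S$, and by Step 1 it is orthogonal to each member of $S$. This proves the claim.

For nonempty $S$ we have $E_S\cdot(D-E_S)\geqslant|S|>0$. So $(*)$ implies $\nu(c_0-2D)\geqslant0$.

\textbf{Step 3: reflections.} We find $k-9$ pairwise orthogonal vectors of square $-1$ whose reflections preserve the signs of walls.

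Suppose first that $\nu(c_0-2D)\geqslant1$. Then $c_0-2D$ is a wall of smaller degree than $c_0$, so it is negative. Thus $D-c_0\in\mathcal E$, and Step 2 gives $D=c_0+E_S$. By \eqref{eq:nu} we have $0\leqslant D^2=9-k+|S|$, so $S$ contains the required vectors.

Suppose instead that $\nu(c_0-2D)=0$. We claim that $D$ is tame. Otherwise there are positive walls $-c$ and $c+2D$. Both have degree less than $2D\cdot v$, so by Step 2 they equal $c_0+2E_S$ and $c_0+2E_T$ for some $S$ and $T$. Then $D=c_0+E_S+E_T$, and
\[
0=\nu(c_0-2D)=\nu(c_0+2E_S+2E_T)=1+E_S\cdot E_T.
\]
By Step 1 some $E$ lies in $S\cap T$. But then $D\cdot E=-1$, although $D$ is nef. So $D$ is tame.

By \eqref{eq:nu} we have $D^2\geqslant-1$ and $c_0\cdot D=D^2+2$. If $D^2=-1$, then $D\in\mathcal X$ and $D$ is not nef. Hence $D^2\geqslant0$. Let $c$ be a wall with $c\cdot D\geqslant-D^2$. Then $c+2jD$ is a wall for all $j\geqslant0$, and it is positive for large $j$. By tameness $c$ is positive. Applying this to $\pm c$, we see that no wall has $|c\cdot D|\leqslant D^2$, and that every wall has the sign of $c\cdot D$. Reflections that fix $D$ therefore preserve signs, and Lemma \ref{lemma:sphere} supplies the required vectors.

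\textbf{Step 4: the basis.} Call these vectors $e_{10},\dots,e_k$, and let $H'$ be their orthogonal complement, of signature $(1,9)$. The projection $c'\in H'$ of a wall $c$ is the average of $c$ and its image under the product of the reflections. So $c'\cdot v$ is nonzero and has the sign of $c\cdot v$. In particular $H'$ is odd, since otherwise $e_{10}+\dots+e_k$ would be a wall with $c'=0$. Identify $H'$ with $\mathrm I_{1,9}$ so that $h\cdot v>0$. Each $c\cdot e_i$ is odd, so $c'^2\geqslant c^2+k-9\geqslant0$. Therefore $c\cdot h=c'\cdot h$ has the same sign as $c'\cdot v$.
\end{proof}

\section{Obstructions}\label{sec:obstructions}

Let $W$ have boundary $S^3_n(K)$ and positive definite intersection form $L$. After surgery on loops we may assume $b_1(W)=0$. Let $X=X_n(K)\cup-W$, where $X_n(K)$ is the trace of the surgery. Then $b_1(X)=0$ and $b^+(X)=1$. For any $g\geqslant g_4(K)$, the generator of $H_2(X_n(K))$ is represented by a surface $\Sigma$ of genus $g$ and square $n$. We also write $\Sigma$ for its class in
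\[
H=H_2(X)/\Tor\cong H^2(X)/\Tor.
\]
The exact sequence of $(X,W)$ gives $L=-\Sigma^\perp$. If $W$ has torsion-free homology, then $H_1(X)=0$.

\subsection{Correction terms and finiteness}

\begin{proof}[Proof of Theorem \ref{thm:finite}]
(i) If $L$ weakly fills $Y$, then $\det L$ divides $|H_1(Y)|$. By Ozsv\'ath and Szab\'o \cite[Theorem 9.6]{OSz}, we also have $\delta(L)\leqslant-4\min_{\mathfrak t}d(Y,\mathfrak t)$. Apply Corollary \ref{cor:finite}.

(ii) Blow up $X$ at $n-1$ points of the core of the $2$-handle, and let $\Sigma'=\Sigma-\sum e_i$. The blow-up contains $X_1(K)$, so the unimodular lattice $U=-\Sigma'^\perp$ weakly fills $S^3_1(K)$. By \cite[Proposition 1.6]{NW} and \cite[Theorem 2.3]{Ras},
\[
\delta(U)\leqslant-4d(S^3_1(K))=8V_0(K)\leqslant8\lceil g_4(K)/2\rceil.
\]
Write $U=U'\oplus\langle1\rangle^j$ with $U'$ reduced. Inside $U$, the lattice $L$ is the complement of the $n-1$ vectors $\Sigma'-e_i$, which have square $2$ and pairwise products $1$. Either they all lie in $U'$, or they all lie in $\langle1\rangle^j$ and involve at most $n$ coordinates. So $L$, of rank $\rk U'+j-n+1$, contains at least $j-n$ orthonormal vectors. Its reduced part has rank at most $\rk U'+1$.
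\end{proof}

\subsection{Empty Seiberg--Witten moduli spaces}

From now on, $X$ is any closed $4$-manifold with $b_1=0$ and $b^+=1$, and $\Sigma\subset X$ is a surface of genus $g$ and square $n>0$. Set
\[
a=2g-2-n.
\]
Given $\Lambda\in H^2(X;\Z)$ and a connection $B$ on the corresponding line bundle, consider the equations
\begin{equation}\label{eq:sw}
D_A\Phi=0,\qquad F_A^+-F_B^+=(\Phi\Phi^*)_0,
\end{equation}
where $A$ is a connection on the determinant line of a spin$^c$ structure $\mathfrak s$. The moduli space $M_{\mathfrak s}$ has expected dimension $2\nu(c)-2$, where $c=c_1(\mathfrak s)\in H$.

Let $\omega_X$ be a self-dual harmonic form with $\omega_X\cdot\Sigma>0$. There are two chambers, according to the sign of $(c-\Lambda)\cdot\omega_X$. Let $S^\pm(c)$ be the corresponding Seiberg--Witten invariants, summed over all $\mathfrak s$ with $c_1(\mathfrak s)=c$ in $H$. If $c$ is a wall, the wall-crossing formula \cite{KM,LL} gives
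\begin{equation}\label{eq:wallcrossing}
S^+(c)-S^-(c)=\pm|H_1(X)|.
\end{equation}

We need a form of the adjunction inequality in which the moduli spaces themselves are empty. We obtain it from Witten's analysis of the K\"ahler case \cite{Wit}, carried out on a surface with a cusp as in \cite{Biq}.

\begin{lemma}\label{lemma:empty}
Given $\Lambda$, there are a metric on $X$ and a connection $B$ with the following property. If $c=c_1(\mathfrak s)$ is a wall and $M_{\mathfrak s}\neq\emptyset$, then
\[
c\cdot\Sigma<\Lambda\cdot\Sigma\ \Longrightarrow\ c\cdot\Sigma\geqslant-a,\qquad\qquad c\cdot\Sigma>\Lambda\cdot\Sigma\ \Longrightarrow\ c\cdot\Sigma\leqslant a.
\]
This persists under small perturbations of the metric and the equations.
\end{lemma}

\begin{proof}
\textbf{Step 1: a K\"ahler model.} Let $V$ be an open tubular neighbourhood of $\Sigma$, with boundary the circle bundle $Y$. Choose a connection form $\theta$ on $Y$ such that $d\theta$ is the area form of a metric $\mathsf g_\Sigma$ of area $2\pi n$. For large $R$, identify $V\setminus\Sigma$ with $(1,R)\times Y$, with $\Sigma$ at $x=R$, and set
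\[
\mathsf h=\phi(x)^{-1}dx^2+\phi(x)\,\theta^2+x\,\mathsf g_\Sigma.
\]
Here $\phi$ is smooth and positive. On $(1,3]$ it is independent of $R$, and on $(1,2]$ it equals $(x-1)^2$. On $[3,R)$ it equals $R\phi_1(x/R)$, for a fixed function with $\phi_1(y)=y$ for $y\leqslant1/2$ and $\phi_1(y)=2(1-y)$ near $1$.

This is Calabi's ansatz. The metric extends smoothly over $\Sigma$, and is K\"ahler for the given orientation, with form $\omega=d(x\theta)$. The surface $\Sigma$ is a complex curve, on which the canonical bundle $K_V$ has degree $a$. The scalar curvature is $(\scal_\Sigma-(x\phi)'')/x=O(1/x)$, and the volume form is $x\,dx\wedge\theta\wedge d\theta$. Hence $\int_V\scal^2=O(\log R)$. On the end, the substitution $x=1+e^{-s}$ gives
\begin{equation}\label{eq:cusp}
\mathsf h=ds^2+f^2\theta^2+(1+f)\,\mathsf g_\Sigma,\qquad f=e^{-s},\quad s\geqslant0.
\end{equation}
So $V$ is complete and has finite volume.

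\textbf{Step 2: metrics on $X$.} Fix a smooth $f_0>0$ with $f_0(s)=e^{|s|}$ for $|s|\geqslant1$. Define a metric $\mathsf g_j$ on $X$ as follows. Use $\mathsf h$ on $\{x\geqslant2\}$, then use \eqref{eq:cusp} on $[0,2j]\times Y$ with $f(s)=e^{-j}f_0(s-j)$, and extend over the remaining piece $X_0$ by a metric independent of $j$ and $R$. These metrics agree with $\mathsf h$ on an exhaustion of $V$. Their necks have uniformly bounded volume and scalar curvature, since $f$, $f'/f$, $f''/f$ and $\int f$ are bounded.

Fix a cut-off function $\psi$ that vanishes on $[0,1/2]$ and equals $1$ near $1$. Choose $B$ with
\[
\frac{i}{2\pi}F_B=\frac{\Lambda\cdot\Sigma}{2\pi n}\,d\bigl(\psi(x/R)\theta\bigr)+\lambda_0,
\]
where $\lambda_0$ is a fixed closed form, supported in $X_0$, representing $\Lambda-\frac1n(\Lambda\cdot\Sigma)\Sigma$. On $V$ the form $F_B$ has type $(1,1)$, and $\|F_B\|_{L^2}$ is independent of $j$ and $R$.

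Let $(A,\Phi)$ solve \eqref{eq:sw} for $\mathsf g_j$, with $c$ a wall. The Weitzenb\"ock formula bounds $\sup|\Phi|$ independently of $j$ and $c$. It also gives $\int|\Phi|^4\leqslant C\int(\scal^2+|F_B|^2)$. Since $\|F_A\|^2=2\|F_A^+\|^2-4\pi^2c^2$ and $c^2>\sigma$, we obtain
\begin{equation}\label{eq:energy}
\|F_A-F_B\|_{L^2}^2\leqslant C\log R,
\end{equation}
with $C$ independent of $j$, $R$ and $c$.

\textbf{Step 3: the limit.} Fix a large $R$, and suppose that for every $j$ some solution violates the conclusion. By \eqref{eq:energy} the numbers $c\cdot\Sigma$ are bounded, so we may assume they are constant. After gauge transformations, a subsequence converges on compact sets to a solution $(A,\Phi)$ on $V$ that has $\Phi$ bounded and satisfies \eqref{eq:energy}.

Write $\Phi=(\alpha,\beta)\in\Omega^0(E)\oplus\Omega^{0,2}(E)$, where the determinant line is $E^2\otimes K_V^{-1}$. For certain constants $C_1,C_2>0$ the equations read
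\[
\bar\partial\alpha+\bar\partial^*\beta=0,\qquad F_E^{0,2}=C_1\bar\alpha\beta,\qquad i(F_A-F_B)\wedge\omega=C_2(|\beta|^2-|\alpha|^2)\,\omega^2.
\]
The first two give $C_1|\alpha|^2\beta+\bar\partial\bar\partial^*\beta=0$. Pairing with $\zeta^2\beta$, for a compactly supported function $\zeta$, we find
\[
\int\zeta^2\bigl(|\alpha|^2|\beta|^2+|\bar\partial^*\beta|^2\bigr)\leqslant C\int|d\zeta|^2|\beta|^2.
\]
The right side tends to zero as the cut-off moves down the cusp. So $F_E^{0,2}=0$, and $\alpha$ and $\bar\beta$ are holomorphic sections of $E$ and $K_V\otimes E^{-1}$.

If a nonzero holomorphic section of a line bundle on $V$ vanishes to order $m\geqslant 0$ along $\Sigma$, the bundle has degree at least $mn\geqslant0$ on $\Sigma$. Our two bundles have degrees $(a\pm c\cdot\Sigma)/2$. Hence $\alpha\not\equiv0$ implies $c\cdot\Sigma\geqslant-a$, and $\beta\not\equiv0$ implies $c\cdot\Sigma\leqslant a$.

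Finally, fix $\chi(x)$ equal to $x$ for $x\leqslant2$ and to $0$ for $x\geqslant3$. The form $\omega-d(\chi\theta)$ has compact support in $V$ and is dual to $2\pi R\,\Sigma$. The $L^2$ norm of $d(\chi\theta)$ is finite and independent of $R$. So by \eqref{eq:energy},
\[
\int_V\frac i{2\pi}(F_A-F_B)\wedge\omega=2\pi R\,(c-\Lambda)\cdot\Sigma+O(\sqrt{\log R}).
\]
As $R$ is large, the third equation shows that $\alpha\not\equiv0$ if $c\cdot\Sigma<\Lambda\cdot\Sigma$, and that $\beta\not\equiv0$ if $c\cdot\Sigma>\Lambda\cdot\Sigma$. This contradicts our assumption.

For the last assertion, the a priori bounds leave only finitely many walls to consider for nearby parameters. For each of these, emptiness is an open condition by compactness.
\end{proof}

Take $\Lambda=\mp m\Sigma$ with $m$ large. Then $c-\Lambda$ has positive square, so the chamber does not depend on the metric. For a wall $c$ we deduce that $S^+(c)=0$ if $c\cdot\Sigma>a$, and that $S^-(c)=0$ if $c\cdot\Sigma<-a$. With \eqref{eq:wallcrossing} this recovers two known facts about walls (see \cite{KM,Str}):
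\begin{equation}\label{eq:adjunction}
S^-(c)\neq0\ \text{ if }\ c\cdot\Sigma>a,\qquad\qquad |c\cdot\Sigma|\geqslant-a.
\end{equation}

\subsection{Input from $\mathrm{PU}(2)$ monopoles}

The reducible $\mathrm{PU}(2)$ monopoles associated to $\Lambda$ are the solutions of \eqref{eq:sw}, with a small generic perturbation \cite[Section 2.3]{FL1}.

\begin{theorem}[Feehan--Leness]\label{thm:FL}
Suppose that $\Lambda+w_2(X)\in H^2(X;\Z/2)$ has no torsion integral lift, and fix a generic metric and perturbation. Let $p$ be the maximum of $(c_1(\mathfrak s)-\Lambda)^2$ over all $\mathfrak s$ with $M_{\mathfrak s}\neq\emptyset$, and assume that the nonempty moduli spaces attaining it have dimension zero. Put
\[
q=\tfrac14(p+\Lambda^2-\sigma),\qquad N=q-p-4.
\]
If $q\geqslant2$ and $N\geqslant0$, then for all $x\in H\otimes\R$,
\[
\sum_{c\,:\,(c-\Lambda)^2=p}\pm\, S^{\epsilon(c)}(c)\,\bigl((c-\Lambda)\cdot x\bigr)^N=0,
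\]
where $\epsilon(c)$ is the sign of $(c-\Lambda)\cdot\omega_X$.
\end{theorem}

This is \cite[Theorem 1.2 (c)]{FL2}, where in the notation of that paper $r(\Lambda)=-p-3$, $i(\Lambda)=r(\Lambda)+4q$ and $\delta=N$. As explained after Remark 1.3 there, the hypothesis that $X$ be ``effective'' is not needed when $r(\Lambda)$ is defined by nonempty moduli spaces, as it is here. The sign attached to $\mathfrak s$ depends only on $c_1(\mathfrak s)$ modulo torsion, which allows us to group the terms into $S^\pm(c)$.

\begin{prop}\label{prop:pair}
Suppose $a\leqslant0$. Let $c$ and $c'=c+2D$ be distinct walls with
\[
\nu(c)=1,\qquad D^2\leqslant\nu(c')-3,\qquad0\leqslant c\cdot\Sigma\leqslant c'\cdot\Sigma.
\]
Put $\Lambda=c+D$. Assume that $(b-\Lambda)^2<D^2$ for every wall $b\neq c,c'$ with $0\leqslant b\cdot\Sigma\leqslant\Lambda\cdot\Sigma$.

\emph{(i)} It is impossible that $0<c\cdot\Sigma<c'\cdot\Sigma$.

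\emph{(ii)} If $H_1(X)=0$ and $\nu(c')=1$, then $S^+(c)+S^+(c')$ is odd.
\end{prop}

\begin{proof}
We work on $X\#\cpbar$, with exceptional class $e$, and choose an integral lift of $\Lambda$. Since $\Lambda+w_2$ is odd on $e$, it has no torsion lift. Use a small generic perturbation of the data given by Lemma \ref{lemma:empty}.

Nonempty moduli spaces have non-negative expected dimension. By the lemma, their classes therefore have the form $b+me$, with $m$ odd and $b$ a wall of $X$ satisfying $0\leqslant b\cdot\Sigma\leqslant\Lambda\cdot\Sigma$. For these classes $(b+me-\Lambda)^2\leqslant D^2-1$, and equality is possible only for $c\pm e$ and $c'\pm e$. The moduli spaces for $c'\pm e$ are empty in the situation of (i), and have dimension zero in that of (ii). For $p=D^2-1$ we compute
\[
q=\nu(c)+\nu(c')\geqslant2,\qquad N=\nu(c')-D^2-2\geqslant1.
\]
So the identity of Theorem \ref{thm:FL} holds with this $p$; it is trivial if all four classes have empty moduli spaces.

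Choose $x$ with $(D+e)\cdot x=0$ and $(D-e)\cdot x\neq0$. Only the terms for $c+e=\Lambda-(D-e)$ and $c'-e=\Lambda+(D-e)$ survive, and they lie in opposite chambers. By the blow-up formula,
\[
S^{\epsilon}(c)=\pm S^{-\epsilon}(c')
\]
for some sign $\epsilon$. Part (ii) now follows from \eqref{eq:wallcrossing}. In the situation of (i) the right side vanishes, hence so does the left. Then one of $S^-(c)$ and $S^-(c')$ is zero, contrary to \eqref{eq:adjunction}.
\end{proof}

\subsection{Proofs of parts (i) of Theorems \ref{thm:genus2} and \ref{thm:large}}

\begin{proof}[Proof of Theorem \ref{thm:genus2} (i)]
By the classification in \cite{GS}, it suffices to exclude $\Gamma_{12}\oplus\langle n\rangle\oplus\langle1\rangle^j$ for $n=2,3$. Such a filling gives $X$ with $H_1(X)=0$, a surface $\Sigma$ of genus $2$, and a splitting
\[
H=H'\oplus(-\Gamma_{12})\oplus\langle-1\rangle^j,
\]
where $H'$ is indefinite unimodular of rank $2$ and contains $\Sigma$. If $n=2$, then $H'$ is even, because $2$ is not a difference of two squares. If $n=3$, then $H'=\mathrm I_{1,1}$ and we may take $\Sigma=2h-e$. Blowing up a point of $\Sigma$ replaces it by $(h-e)+(h-e')$, and these two summands span an even unimodular plane. So in both cases we may assume that $n=2$, $a=0$, and $H'$ is even.

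Let $\varepsilon_1,\dots,\varepsilon_{12}$ be the standard basis of $\R^{12}$, so that $\Gamma_{12}$ is generated by $D_{12}$ and $\frac12\sum\varepsilon_i$. Its characteristic vectors lie in $2D_{12}^*$, and the shortest ones are the $\pm2\varepsilon_i$. Since $\sigma=-12-j$, the walls orthogonal to $\Sigma$ are exactly the vectors $\pm2\varepsilon_i\pm e_1\pm\dots\pm e_j$. They all have $\nu=1$.

Put $c_i=2\varepsilon_i+e_1+\dots+e_j$. For the pair $c_1,c_2$ we have $D^2=-2$, while every other wall $b$ orthogonal to $\Sigma$ has $(b-\Lambda)^2\leqslant-6$. The same holds for the pairs $c_2,c_3$ and $c_1,c_3$. By Proposition \ref{prop:pair} (ii), the three integers
\[
S^+(c_1)+S^+(c_2),\qquad S^+(c_2)+S^+(c_3),\qquad S^+(c_1)+S^+(c_3)
\]
are all odd. But their sum is even.
\end{proof}

Theorem \ref{thm:large} (i) follows at once from the next statement. For earlier genus bounds of this kind, which use only the abelian theory, see \cite{Str,DHL}.

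\begin{theorem}\label{thm:closed}
Let $X$ be closed with $b_1=0$ and $b^+=1$, and let $\Sigma\subset X$ have genus $g$ and square $n\geqslant\max\{1,2g-1\}$. After blowing up away from $\Sigma$, there is an isometry $H\cong\mathrm I_{1,k}$ that takes $\Sigma$ to a normal class $w$ with $g(w)\leqslant g$.
\end{theorem}

\begin{proof}
Here $a<0$, so by \eqref{eq:adjunction} no wall is orthogonal to $\Sigma$. Let $\mathcal W$ be the finite set of walls on which $c\cdot\Sigma$ takes its least positive value. Blow up at least $\max_{\mathcal W}\nu$ times, and enough that $k\geqslant9$. In the blow-up, each $c\in\mathcal W$ has $c\cdot e=\pm1$ for one of the new exceptional classes $e$. If $\nu(c)\geqslant2$, it follows that $c\pm2e\in\mathcal W$.

Choose $\lambda\in\Sigma^\perp$ taking distinct values on $\mathcal W$, and let $c_0\in\mathcal W$ minimize $c\cdot\lambda$. Then $c_0$ is not a midpoint of two other elements of $\mathcal W$, so $\nu(c_0)=1$. Put $v=m\Sigma+\lambda$ with $m$ large. By local finiteness, $c\cdot v$ and $c\cdot\Sigma$ have the same sign for every wall, and $c_0$ is the unique positive wall of least degree with respect to $v$.

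Represent $m\Sigma$ by resolving the intersections of $m$ push-offs of $\Sigma$ that meet positively. Represent $\lambda$ by a fixed surface disjoint from $\Sigma$, and join the two by a tube. The resulting surface represents $v$, and its invariant $a$ equals $ma+O(1)<0$. So Proposition \ref{prop:pair} applies to it.

We now check $(*)$. Let $D\in\mathcal E$ with $\nu(c_0-2D)<0$. Then $D\neq0$, and \eqref{eq:nu} gives $D^2\leqslant\nu(c_0+2D)-3$. By Proposition \ref{prop:pair} (i) there is a positive wall $b=c_0+2A\neq c_0$ with $2A\cdot v\leqslant D\cdot v$ and $(2A-D)^2\geqslant D^2$. The last inequality says that $A\cdot(D-A)\leqslant0$, as required.

Proposition \ref{prop:chamber} now gives a basis $h,e_1,\dots,e_k$ with $h\cdot\Sigma>0$ such that $c\cdot h$ and $c\cdot\Sigma$ have the same sign for every wall. Among such bases choose one that minimizes $d=h\cdot\Sigma$. After permuting the $e_i$ and changing their signs, $\Sigma=dh-\sum b_ie_i$ with $b_1\geqslant\dots\geqslant b_k\geqslant0$.

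Reflection in $h-e_1-e_2-e_3$ gives another basis, with $h'=2h-e_1-e_2-e_3$. The projection of a wall to $\langle h,e_1,e_2,e_3\rangle$ has square at least $6$, so $c\cdot h'$ and $c\cdot h$ have the same sign. Minimality gives $h'\cdot\Sigma\geqslant d$, that is, $d\geqslant b_1+b_2+b_3$. So $\Sigma$ is a normal class $w$.

Finally, $\kappa=3h-\sum e_i$ is a positive wall. By \eqref{eq:adjunction},
\[
n+2-2g(w)=\kappa\cdot w\geqslant n+2-2g.\qedhere
\]
\end{proof}

\section{Constructions}\label{sec:constructions}

\subsection{Curves on rational surfaces}

Let $Z$ be the blow-up of $\cp$ at $k$ points of a smooth cubic. The proper transform $Q$ of the cubic has class $\kappa=3h-\sum e_i$. We take the points very general, so that $\operatorname{Pic}Z\to\operatorname{Pic}Q$ is injective. The following facts are standard in the theory of anticanonical surfaces; here nef has its usual algebro-geometric meaning.

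\begin{lemma}\label{lemma:curves}
A normal class $v$ is effective on $Z$, and is nef if $\kappa\cdot v\geqslant0$. If $\kappa\cdot v>0$ and $v^2>0$, it is represented by a smooth connected curve $C$ of genus $g(v)$, and $\pi_1(Z\setminus C)$ is generated by a meridian.
\end{lemma}

\begin{proof}
A normal class is a non-negative integer combination of the nef classes $h$, $h-e_1$, $2h-e_1-e_2$ and the classes $Q+e_{j+1}+\dots+e_k$ with $3\leqslant j\leqslant k$. So it is effective, and the only irreducible curve it can meet negatively is $Q$.

Suppose $\kappa\cdot v>0$ and $v^2>0$. By Harbourne \cite[Theorem III.1 (a), (b)]{Har}, the system $|v|$ can have a fixed component only if its moving part is a nonzero class orthogonal to $\kappa$. Such a class would restrict trivially to $Q$, so this does not happen. By the same theorem, $|v|$ has no base point, except for one on $Q$ when $\kappa\cdot v=1$. In that case a general member meets $Q$ transversely there, so it is smooth at that point. By Bertini's theorem and the Hodge index theorem, a general member $C$ is smooth and connected.

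Nori \cite[Proposition 3.27]{Nor} shows that the complement of a smooth curve of positive square in a simply connected projective surface has abelian fundamental group. Since a meridian normally generates this group, it generates it.
\end{proof}

\subsection{Fillings constructed from curves}

\begin{proof}[Proof of Theorem \ref{thm:large} (ii)]
We have $\kappa\cdot v=n+2-2g(v)>0$, so Lemma \ref{lemma:curves} gives a curve $C$. Let $F$ be $C$ minus an open disc. Trivialize the tubular neighbourhood of $C$ over $F$ as $F\times D^2$, a $4$-ball with $2g(v)$ one-handles. Since $\pi_1(Z\setminus C)$ is generated by the meridian, we can choose the trivialization so that all loops in $F\times\{1\}$ are null-homotopic in $Z\setminus C$.

Place the $2g(v)$ standard loops of $F$ at distinct levels of $F\times S^1$. They bound immersed discs in the exterior of $C$. After blowing up all double points, the discs are disjoint and embedded. Their neighbourhoods are $2$-handles that cancel the $1$-handles, whatever the framings. The result is a $4$-ball that meets $C$ exactly in $F$.

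Thus $K=\partial F$ has $g_4(K)\leqslant g(v)$, and the union of the ball with a neighbourhood of the disc $C\setminus F$ is $X_n(K)$. Its complement, with the orientation reversed, has boundary $S^3_n(K)$ and form $-v^\perp\oplus\langle1\rangle^j$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:large}]
Let $v$ be given by Theorem \ref{thm:large} (i), and let $l$ be the number of nonzero $b_i$. The reduced part of $-v^\perp$ has rank at most $l$. Call $v$ \emph{small} if $l\leqslant1$, or if $l=2$ and $d=b_1+b_2$. A small class lies in a unimodular summand of rank $2$ with diagonal complement, so the reduced part has rank at most $1$.

If $v$ is not small, then $u=v-(3h-e_1-\dots-e_l)$ is normal. By Lemma \ref{lemma:curves}, $u\cdot v=2g(v)-2$ is non-negative. Also $u^2\geqslant0$: either $\kappa\cdot u\geqslant0$ and $u$ is nef, or $u^2=u\cdot v-\kappa\cdot u>0$. Since $u^2=4g(v)+5-n-l$, part (i) follows.

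Now let $g(v)\leqslant1$. If $v$ is not small, then $u\cdot v=0$ and $u^2\geqslant0$, so $u=0$ and we obtain $\mathscr T_n$. The small classes $dh-be_1$ and $(b_1+b_2)h-b_1e_1-b_2e_2$ have genus $\frac12(d-b-1)(d+b-2)$ and $(b_1-1)(b_2-1)$. The primitive ones give $\langle n\rangle$. The non-primitive ones of genus at most $1$ are $2h$, $3h$ and $4h-2e_1-2e_2$, which give the three remaining cases.

For the trefoil, see \cite{GS} for $\langle n\rangle$, $\mathscr T_n$ and the rational balls with $n=4,9$. For $n=8$, use the complement of a cuspidal curve of bidegree $(2,2)$ in $\mathbb{CP}^1\times\mathbb{CP}^1$.
\end{proof}

\subsection{Final remarks}

For $g\geqslant3$ and $n\leqslant2g-2$ we have proved finiteness and a rank bound, but not a classification. In this range the invariants of walls with $|c\cdot\Sigma|\leqslant a$ are not determined by \eqref{eq:adjunction}, and their moduli spaces can appear in lower levels of the $\mathrm{PU}(2)$ compactification. We do not know whether Theorem \ref{thm:closed}, or the bound of Corollary \ref{cor:large} (i), holds for every $n\geqslant1$. Nor do we know whether $\rho(t)=23t$.

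\end{document}
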